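\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\mM}{\mathcal M}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Rigid multisecant lines and lines on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z\subset\PP^n$ have codimension two and degree $M$. Call a line $k$-rigid if it loses at least $k$ of its points on $Z$ however it is moved. For $k\le\sqrt M$ we prove that there are $O((M^2/k^3)^{n-1})$ such lines, and that this order is sharp. The result contains both Salmon's bound $O(d^2)$ for the lines on a surface of degree $d$ and the Szemer\'edi--Trotter bound. We apply it to the lines on a smooth surface which meet many other lines.
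\end{abstract}

\maketitle

\section{Introduction}

This paper counts the lines in $\PP^n$ which are held in place by many incidences with a subvariety $Z$ of codimension two. A line $\ell\not\subset Z$ is called \emph{$k$-rigid} if every deformation of $\ell$ loses at least $k$ of the points of $\ell\cap Z$ (see Definition \ref{def:rigid}). Our main result is the following.

\begin{Theorem}\label{thm}
For each $n\ge2$ there is a constant $C$ with the following property. Let $Z\subset\PP^n$ be a closed subset of pure codimension two and degree at most $M$, and let $1\le k\le\sqrt M$. Assume that the characteristic is $0$ or exceeds $CM/k$. Then the number of $k$-rigid lines is at most
\[
C\left(M^2/k^3\right)^{n-1}.
\]
\end{Theorem}

Nothing is assumed about the singularities or the components of $Z$. Here are three special cases. By a \emph{$k$-secant} we mean a line $\ell\not\subset Z$ with at least $k$ distinct points on $Z$.

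\begin{Corollary}\label{cor}
After enlarging $C$, the following hold. In (b) and (c), the hypotheses on $k$ and on the characteristic are those of Theorem \ref{thm}.
\begin{enumerate}[(a)]
\item In characteristic $0$ or $p>Cd$, a hypersurface of degree $d$ in $\PP^n$ contains at most $Cd^{n-1}$ isolated lines.
\item Let $Z\subset\PP^3$ be a curve of degree $M$ with only finitely many $s$-secants, where $s\le k/2$. Then $Z$ has at most $CM^4/k^6$ $k$-secants.
\item Let $Z\subset\PP^3$ be a union of $M$ lines. With at most $CM^4/k^6$ exceptions, each line $\ell\not\subset Z$ lies in a plane or smooth quadric $Q$ such that all but at most $k$ points of $\ell\cap Z$ are on lines of $Z$ contained in $Q$.
\end{enumerate}
\end{Corollary}

A version of Theorem \ref{thm} for families of lines (Theorem \ref{thm:fam}) leads to a restriction on the configuration of lines on a smooth surface.

\begin{Theorem}\label{thm:val}
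There is an absolute constant $C$ with the following property. Let $S\subset\PP^3$ be a smooth surface of degree $d\ge3$ in characteristic $0$, and let $t\ge1$. Then the number of lines on $S$ which meet at least $td$ other lines on $S$ is at most
\[
C\left(d^2/t^{5/2}+d/t\right).
\]
\end{Theorem}

The subject begins with Salmon and Clebsch, whose flecnodal divisor shows that a smooth surface of degree $d\ge3$ has at most $d(11d-24)$ lines. Segre \cite{Segre} and Bauer--Rams \cite{BR} lowered the linear term. Segre also showed that a line of the first kind meets at most $8d-14$ others. Rams and Sch\"utt \cite{RS} discovered that on quartics a line of the second kind can exceed this bound, contrary to a claim of Segre, and they gave the first correct proof that a smooth quartic has at most $64$ lines. In higher degree a line can meet $d(d-1)$ others. Theorem \ref{thm:val} limits the number of lines which exceed Segre's bound by a large factor. The Hodge index theorem alone gives $O(d^2/t^2)$ for this number.

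A line on a surface of degree $d$ is a $d$-secant of a general section of the same degree. So Salmon's problem is the case $k\approx\sqrt M$ of the problem of counting multisecants of a space curve. At the other end, Cayley's formula \cite{Cayley} gives about $M^4/12$ quadrisecants, which suggests the bound $O(M^4/k^4)$ for $k$-secants. Theorem \ref{thm} gains a factor $k^2$ and connects the two classical results. For unions of lines, the arguments of Guth--Katz \cite{GK} and Koll\'ar \cite{Kollar} apply when $k$ is at least of order $\sqrt M$, and Corollary \ref{cor}(c) covers the range below.

For $n=2$, a line is $k$-rigid exactly when it contains more than $k$ points of $Z$. Then Theorem \ref{thm} is the main range of the Szemer\'edi--Trotter theorem \cite{ST}, which Lewko \cite{Lewko} and Miao--Xie \cite{MX} recently proved in positive characteristic. The idea of interpolating with high contact at each incidence comes from that work. We combine it with estimates for Hilbert functions in the manner of Chardin--Philippon \cite{CP}, Amoroso--Viada \cite{AV} and Walsh \cite{Walsh}, which we prove in the form needed. Rigidity is akin to the non-degeneracy condition of Elekes--T\'oth \cite{ET}. Its role is to make the interpolation possible inside an arbitrary family of lines, however singular (Sect.~\ref{s:cut}).

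The order of magnitude in Theorem \ref{thm} is sharp for every $n$ and all $k,M$ with $M\ge8(n-1)k^2$ (Example \ref{ex}). A restriction on the characteristic of the stated order is necessary, because the Fermat surface of degree $d=p+1$ has $d^2(d^2-3d+3)$ lines (see \cite{PRS}). Our constants are effective but large. In particular, we do not improve Salmon's coefficient $11$, and we do not determine the maximal number of lines in any degree $d\ge5$.

\medskip\noindent
{\em Convention:} The ground field $K$ is algebraically closed of characteristic $p\ge0$. The degree of a closed set is the sum of the degrees of its components. Implied constants depend only on $n$.

\section{Set-up}\label{s:set-up}

Let $\G$ be the Grassmannian of lines in $\PP^n$, and fix $Z,M,k$ as in Theorem \ref{thm}. An \emph{arc} through $\ell\in\G$ is a non-constant morphism $\beta\colon B\to\G$ from a smooth connected curve, together with a point $0\in B$ such that $\beta(0)=\ell$. Put
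\[
Z_\beta=\{(P,b)\in Z\times B:\ P\in\beta(b)\}.
\]

\begin{Definition}[Rigidity]\label{def:rigid}
Let $\ell\not\subset Z$. A point $P\in\ell\cap Z$ is \emph{lost} along $\beta$ if $(P,0)$ is an isolated point of $Z_\beta$. Otherwise it \emph{persists}. The line $\ell$ is \emph{$k$-rigid} if at least $k$ points are lost along each arc through $\ell$.

An irreducible closed set $V\subset\G$ is \emph{$k$-rigid} if its general member $\ell$ is not contained in $Z$ and loses at least $k$ points along each arc through $\ell$ which is not contained in $V$.
\end{Definition}

If $\dim V=a\le n-1$, let $\delta(V)$ be the number of members of $V$ which meet a general linear subspace of codimension $a+1$. Theorem \ref{thm} is the case $a=0$ of the next statement.

\begin{Theorem}[Families]\label{thm:fam}
Under the hypotheses of Theorem \ref{thm}, let $V_1,\dots,V_N$ be distinct $k$-rigid families of dimension $a\le n-1$. Then
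\[
\sum_i\delta(V_i)\le C\,(M/k)^{2n-2-a}\,k^{1-n}.
\]
\end{Theorem}

Fix the $V_i$, with $N\ge1$, and choose general affine coordinates $x,y_1,\dots,y_{n-1}$ on $\PP^n$. Then the general member of each $V_i$ misses $Z$ at infinity and has the form $y=c+xs$ with all $s_j\neq0$. We use $k$-th roots of the slopes as coordinates, so that a single notion of degree will suffice. Put $m=2n-1$, and consider $\A^m$ with coordinates $(x,y,q)$, the projection $\pi(x,y,q)=(x,y)$, and the flow
\[
\varphi_\tau(x,y,q)=(x+\tau,\ y+\tau q^k,\ q),\qquad q^k=(q_1^k,\dots,q_{n-1}^k).
\]
Its orbits are straight lines in $\A^m$. The functions $c=y-xq^k$ and $q$ are coordinates on the orbit space $\Omega\cong\A^{2n-2}$, and $\A^m\cong\A^1\times\Omega$. Projecting an orbit by $\pi$ defines a morphism $\gamma\colon\Omega\to\G$, which is finite and flat over an affine chart. \emph{Degrees are always taken in the coordinates $(x,y,q)$.}

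For $F\in R=K[x,y,q]$ write $F\circ\varphi_\tau=\sum_i\tau^i\,\partial_iF$. Then $\partial_1$ is a derivation, $i!\,\partial_i=\partial_1^i$, and
\begin{equation}\label{eq:deg}
\deg\partial_iF\le\deg F+ik,\qquad \partial_iF=0\ \text{ for } i>\deg F.
\end{equation}
If $F$ vanishes on an orbit, then so do all $\partial_iF$.

We call the irreducible components of the sets $\A^1\times\gamma^{-1}(V_i)$ \emph{atoms}. By flatness, each atom has dimension $a+1$ and dominates its family $V_i$.

\begin{Lemma}[Atoms]\label{lem:atoms}
If $p\nmid k$, the degrees of the atoms add up to at least $k^{n-1}\sum\delta(V_i)$.
\end{Lemma}

\begin{proof}
A general affine subspace $\Lambda\subset\A^n$ of codimension $a+1$ meets $\delta(V_i)$ members of $V_i$. Each of them meets $\Lambda$ in one point and has non-zero slopes, so it is the image of $k^{n-1}$ orbits. Hence the linear space $\pi^{-1}(\Lambda)$ meets the atoms over $V_i$ in exactly $k^{n-1}\delta(V_i)$ points. Now apply B\'ezout's inequality.
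\end{proof}

We shall use two standard facts \cite[14.4.4, 15.5.1]{EGA}. Let $\psi\colon X\to Y$ be a morphism of varieties, with $Y$ irreducible and normal and $X$ of pure dimension $\dim Y$.
\begin{enumerate}
\item[(F1)] The morphism $\psi$ is universally open at each point which is isolated in its fibre.
\item[(F2)] No fibre has more isolated points than the general fibre.
\end{enumerate}

\section{Hilbert functions}\label{s:hilb}

For an ideal $\fq\subset R$, let $h(\fq,T)$ be the dimension of the image in $R/\fq$ of the polynomials of degree at most $T$. If $\fq$ is the ideal of a closed set $W$, we write $h(W,T)$. For $W$ of pure dimension $e$ and $T\ge1$ we have
\begin{equation}\label{eq:upper}
h(W,T)\le(e+1)\,T^e\deg W.
\end{equation}
Indeed, for irreducible $W$ the $T$-th Veronese image has degree $T^e\deg W$ and spans a projective space of dimension $h(W,T)-1$. Hence $h(W,T)\le T^e\deg W+e$. The general case follows by summing over the components.

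A lower bound requires information on the equations of $W$. We say that an irreducible closed set $W\subset\A^m$ has \emph{level $\le D$} if it is an irreducible component of the zero set of some collection of polynomials of degree at most $D$. The other components may have any dimension. We begin with dimension zero, using the B\'ezoutian as in \cite{SS}.

\begin{Lemma}[Isolated zeros]\label{lem:zero}
Let $E$ be a field and let $g_1,\dots,g_r\in E[w_1,\dots,w_r]$ have degree at most $D$. Let $A$ be the local ring of the scheme $\{g_1=\dots=g_r=0\}$ at an isolated point. Then the polynomials of degree at most $rD$ span $A$ over $E$.
\end{Lemma}

\begin{proof}
Write $g_i(w)-g_i(w')=\sum_ja_{ij}(w,w')(w_j-w_j')$ with $\deg a_{ij}<D$. Let $\Delta\in A\otimes_EA$ be the class of $\det(a_{ij})$. By Cramer's rule, $(w_j\otimes1)\Delta=(1\otimes w_j)\Delta$. Since the $w_j$ generate $A$, the subspace
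\[
J=\{(\mathrm{id}\otimes\lambda)(\Delta):\ \lambda\in\operatorname{Hom}_E(A,E)\}
\]
is an ideal of $A$. Its elements are classes of polynomials of degree at most $rD$.

Suppose that $J\neq A$. Then $J$ vanishes at an isolated zero $z$ of the $g_i$ over $\bar E$. So $\det(a_{ij}(z,w'))$ is zero in the local ring of $\bar E[w']/(g_1,\dots,g_r)$ at $z$. However, $g_i(w')=\sum_ja_{ij}(z,w')(w'_j-z_j)$. By Wiebe's theorem \cite{Wiebe}, the determinant of such a matrix generates the socle of this Artinian complete intersection, and in particular it is non-zero.
\end{proof}

\begin{Lemma}[Lower bound]\label{lem:lower}
Let $W$ have dimension $e$, level $\le D$ and prime ideal $\fp$. Let $\fq\supset\fp^s$ be a $\fp$-primary ideal, and let $\lambda$ be the length of $(R/\fq)_\fp$. Then
\[
h(\fq,T)\ge\frac{\lambda\,T^e\deg W}{2^m\,m!}\qquad\text{for } T\ge2msD.
\]
\end{Lemma}

\begin{proof}
Put $r=m-e$. Taking general linear combinations, we find $f_1,\dots,f_r$ of degree at most $D$ such that $\fp$ is minimal over $(f_1,\dots,f_r)$. Choose general linear coordinates $u_1,\dots,u_e,w_1,\dots,w_r$, so that $K(W)$ has degree $\deg W$ over $E=K(u)$. Then $E[w]/\fq E[w]$ has dimension $\lambda\deg W$ over $E$. It is a quotient of the local ring of $\{f_1^s=\dots=f_r^s=0\}$ at the isolated point $\fp E[w]$. By Lemma \ref{lem:zero} it has a basis of monomials in $w$ of degree at most $rsD\le T/2$. The products of these with the monomials in $u$ of degree at most $T-rsD$ are $K$-linearly independent modulo $\fq$. There are at least $\lambda\deg W\cdot(T/2)^e/e!$ such products.
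\end{proof}

From now on we put $\kappa=2^m(m+1)!$. The next lemma says that a variety of large level lies in a bigger variety of much smaller degree.

\begin{Lemma}[Enlarging]\label{lem:enlarge}
Let $W$ be irreducible of dimension $e\ge1$, and let $D\ge1$ be an integer. Then either $W$ has level $\le(2m)^mD$, or there is an irreducible closed set $W^+\supset W$ of dimension $e^+>e$ such that
\[
D^{\,e^+-e}\deg W^+\le\kappa\deg W.
\]
\end{Lemma}

\begin{proof}
For $0\le i\le m$ put $T_i=(2m)^iD$. Let $X_i$ be the zero set of all polynomials of degree at most $T_i$ which vanish on $W$, and let $e_i$ be the largest dimension of a component of $X_i$ containing $W$. Since $m\ge e_0\ge\dots\ge e_m\ge1$, we have $e_i=e_{i+1}$ for some $i$. Call this number $e^+$, and let $W^+\supset W$ be a component of $X_{i+1}$ of dimension $e^+$. It is also a component of $X_i$, so it has level $\le T_i$. If $W^+=W$, we are done.

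Otherwise put $T=T_{i+1}$. The same polynomials of degree at most $T$ vanish on $W$ and on $W^+$. Hence Lemma \ref{lem:lower} and \eqref{eq:upper} give
\[
\frac{T^{e^+}\deg W^+}{2^m\,m!}\le h(W^+,T)=h(W,T)\le(m+1)\,T^e\deg W.
\]
As $T\ge D$, the claim follows.
\end{proof}

\section{Cutting by a hypersurface}\label{s:cut}

The following proposition is the only place where rigidity is used.

\begin{Proposition}[Cutting]\label{prop}
Let $D\ge M/k$ be an integer, and assume $p=0$ or $p>D$. Let $W\subset\A^m$ be irreducible of dimension $e>a+1$ and level $\le D$. Then some polynomial of degree at most $\kappa^2D$ vanishes on every atom contained in $W$, but not on $W$.
\end{Proposition}

Note that $k\le M/k\le D$. Let $\fp$ be the ideal of $W$. We distinguish whether or not the flow is tangent to $W$.

\subsection{Proof of Proposition \ref{prop} if $\partial_1\fp\not\subset\fp$}
Put $s=\kappa+1$, and let $\fq$ be the kernel of the ring homomorphism
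\[
R\longrightarrow K(W)[\tau]/(\tau^s),\qquad F\longmapsto\sum_{i<s}\tau^i\,(\partial_iF)|_W.
\]
This ideal is $\fp$-primary and contains $\fp^s$. By assumption some $g\in\fp$ maps to $\tau$ times a unit. The ideals generated by $1,g,\dots,g^s$ in $(R/\fq)_\fp$ are therefore distinct, so this ring has length at least $s$.

For $T=2msD$, Lemma \ref{lem:lower} and \eqref{eq:upper} give $h(\fq,T)>h(\fp,T)$. So there is $F\in\fp\setminus\fq$ of degree at most $T$, and $\partial_iF\notin\fp$ for some $i<s$. The polynomial $\partial_iF$ vanishes on every orbit contained in $W$, hence on every atom in $W$. By \eqref{eq:deg}, its degree is at most $(2m+1)sD\le\kappa^2D$. \qed

\subsection{Proof of Proposition \ref{prop} if $\partial_1\fp\subset\fp$}
Let $f\in\fp$ have degree at most $D$. Since $p=0$ or $p>D$, we have $\partial_if=\partial_1^if/i!\in\fp$ for $i\le D$, and $\partial_if=0$ for $i>D$. Thus $f$ vanishes on the irreducible set $\bigcup_\tau\varphi_\tau(W)$. As $W$ has level $\le D$, this set equals $W$. Consequently $W=\A^1\times U$, where $U\subset\Omega$ is irreducible of dimension $e-1>a$.

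Let $\tilde U\to U$ be the normalisation, and let $\nu\colon\tilde W=\A^1\times\tilde U\to W$ be the induced map. Write $Z^\circ=Z\cap\A^n$ and
\[
Y=(\pi\circ\nu)^{-1}(Z^\circ)\subset\tilde W.
\]
The set $Y$ is cut out of $\tilde W\times Z^\circ$ by $n$ equations, so all its components have dimension at least $e-2$. Let $Y_0$ be the union of those of dimension exactly $e-2$, and put $I=\nu(Y_0)$.

\begin{Lemma}[Degree of $I$]\label{lem:degI}
We have $\deg I\le M\deg W$.
\end{Lemma}

\begin{proof}
Take a general linear map $\lambda\colon\A^m\to\A^{e-2}$ and consider
\[
\psi\colon\tilde W\times Z^\circ\to\A^n\times\A^{e-2},\qquad(w,z)\mapsto\bigl(\pi\nu(w)-z,\ \lambda\nu(w)\bigr).
\]
Both sides have pure dimension $n+e-2$. For general $\xi$, the space $\lambda^{-1}(\xi)$ meets $I$ in $\deg I$ points, and their preimages in $Y_0$ lie on no larger component of $Y$. So the fibre of $\psi$ over $(0,\xi)$ has at least $\deg I$ isolated points. A general fibre of $\psi$ is finite and avoids the locus where $\nu$ is not an isomorphism. It is therefore a finite linear section of $W\times Z^\circ\subset\A^{m+n}$, and has at most $M\deg W$ points. We conclude by (F2).
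\end{proof}

\begin{Lemma}[Lost points]\label{lem:lost}
A general orbit of an atom contained in $W$ meets $I$ in at least $k$ points.
\end{Lemma}

\begin{proof}
Let the atom lie over $V_i$, and let $u\in U$ be the orbit, so that $\ell=\gamma(u)$ is a general member of $V_i$. Pick $\tilde u\in\tilde U$ over $u$. The map $\tilde U\to\G$ is quasi-finite and $\dim\tilde U>\dim V_i$. Hence there is an irreducible curve in $\tilde U$ through $\tilde u$ which does not map into $V_i$. Its normalisation $B$, with a point $0$ over $\tilde u$, gives an arc $\beta$ through $\ell$. At least $k$ points of $\ell\cap Z$ are lost along $\beta$, and they all lie in $\A^n$.

Let $P$ be one of them. It suffices to show that $w=(x(P),\tilde u)\in Y$ belongs to $Y_0$. If not, $w$ lies on a component $Y'$ of dimension at least $e-1$. The fibre of $Y'\to\tilde U$ over $\tilde u$ is finite because $\ell\not\subset Z$. So $\dim Y'=\dim\tilde U$, and by (F1) the point $(w,0)$ is not isolated in $Y'\times_{\tilde U}B$. This fibre product maps injectively to $Z_\beta$, with $(w,0)$ going to $(P,0)$. Hence $P$ persists, a contradiction.
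\end{proof}

Now put $T=\kappa^2D$ and $j=\lfloor T/k\rfloor+1\le2T/k$. On the polynomials $F$ of degree at most $T$ we impose the linear conditions
\begin{equation}\label{eq:cond}
(\partial_iF)|_I=0\qquad(0\le i<j).
\end{equation}
By \eqref{eq:deg}, these $\partial_iF$ have degree at most $2T$. By \eqref{eq:upper} and Lemma \ref{lem:degI}, the number of independent conditions is at most
\[
\frac{2T}{k}\,(e-1)(2T)^{e-2}M\deg W\le2^mm\,D\,T^{e-1}\deg W<\frac{T^e\deg W}{2^m\,m!}.
\]
By Lemma \ref{lem:lower} this is less than $h(W,T)$. So \eqref{eq:cond} has a solution $F\notin\fp$.

On an orbit as in Lemma \ref{lem:lost}, $F$ is a polynomial in $x$ of degree at most $T$ with $k$ zeros of order at least $j$. Since $jk>T$, it vanishes identically. Hence $F$ vanishes on all atoms in $W$. \qed

\section{The number of rigid lines}\label{s:count}

We cannot simply iterate Proposition \ref{prop}, since it gives no bound on the level of the components of the section. Instead we apply it once, to a variety in which the atoms are most concentrated.

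\subsection{Proof of Theorems \ref{thm} and \ref{thm:fam}}
Put $b=4\kappa^3(2m)^m$ and
\[
D_e=b^{\,m+1-e}\lceil M/k\rceil\quad(1\le e\le m+1),\qquad\omega_e=\prod_{i=a+2}^eD_i\quad(a+1\le e\le m).
\]
Taking $C\ge2b^m$, we have $p=0$ or $p>D_1$. In particular $p\nmid k$.

For an irreducible closed set $W\subset\A^m$ of dimension $e\ge a+1$, let $\mu(W)$ be the total degree of the atoms contained in $W$, and put
\[
\rho(W)=\frac{\mu(W)}{\omega_e\deg W}.
\]
An atom has $\rho=1$. Since $\mu$ is bounded, $\rho$ takes only finitely many values $\ge1$. Choose $W$ with $\rho(W)$ maximal. We claim that $e=a+1$.

Suppose that $e>a+1$, and apply Lemma \ref{lem:enlarge} with $D=2\kappa D_{e+1}$. In its second alternative we would have
\[
\omega_{e^+}\deg W^+\le\omega_eD_{e+1}^{\,e^+-e}\deg W^+\le\tfrac12\,\omega_e\deg W,
\]
and thus $\rho(W^+)\ge2\rho(W)$, which is impossible. Hence $W$ has level $\le2\kappa(2m)^mD_{e+1}$. Proposition \ref{prop} now gives a polynomial $F$ of degree at most $D_e/2$ which vanishes on all atoms in $W$, but not on $W$. The components $W'$ of $W\cap\{F=0\}$ have dimension $e-1$ and satisfy
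\[
\sum\mu(W')\ge\mu(W),\qquad\sum\omega_{e-1}\deg W'\le\tfrac12\,\omega_e\deg W.
\]
So $\rho(W')\ge2\rho(W)$ for one of them. This contradiction proves the claim.

It follows that $W$ is an atom and that the maximum of $\rho$ is $1$. In particular $\rho(\A^m)\le1$. With Lemma \ref{lem:atoms} we obtain
\[
k^{n-1}\sum\delta(V_i)\le\mu(\A^m)\le\omega_m\le(2b^mM/k)^{2n-2-a}.
\]
This is the assertion. \qed

\subsection{Sharpness}

\begin{Example}\label{ex}
We take a product of Elekes's planar grids \cite{Elekes}. Let $M\ge8(n-1)k^2$, and put $r=k+1$ and $s=\lfloor M/(2(n-1)r^2)\rfloor\ge1$. Let $Z$ be the closure of the union of the flats
\[
\{x=ir+u,\ y_i=v\},\qquad1\le i\le n-1,\quad1\le u\le r,\quad1\le v\le2rs,
\]
with integers $i,u,v$. Then $\deg Z\le M$. Consider the lines
\[
y_i=\alpha_i(x-ir)+c_i\quad(1\le i\le n-1),
\]
with integers $1\le\alpha_i\le s$ and $1\le c_i\le rs$. For each $i$, such a line meets $r$ flats of index $i$, at distinct points which lie on no other flat. Along any arc, some pair $(\alpha_i,c_i)$ varies. Two persisting points of index $i$ would fix that pair, so at least $r-1=k$ points are lost. This gives $(rs^2)^{n-1}$ lines which are $k$-rigid, and $rs^2$ has the order of $M^2/k^3$. The construction works in characteristic $0$ and for $p>CM/k$.
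\end{Example}

\begin{Remark}
The bound of Theorem \ref{thm} fails for lines which are merely isolated among the $k$-secants. For $n=3$, replace the flats of index $2$ by the same number of general lines. In each of the $rs^2$ planes $y_1=\alpha_1(x-r)+c_1$, join two of the points cut out by the general lines. This produces isolated $(r+2)$-secants, and their number has the order of $M^4/k^3$.
\end{Remark}

\section{Lines on hypersurfaces and secants of space curves}\label{s:cor}

\subsection{Proof of Corollary \ref{cor}(a)}
Let $X$ be the hypersurface. It has finitely many isolated lines, and for $d<4n$ their number is bounded in terms of $n$ by B\'ezout's inequality. So let $d\ge4n$. Let $Z$ be the intersection of $X$ with a general hypersurface of degree $d$, and put $M=d^2$.

Let $\ell\subset X$ be an isolated line. Each line $\ell'\not\subset X$ carries the divisor $X\cap\ell'$ of degree $d$. The closure of the graph of this assignment is irreducible of dimension $2n-2$. Its fibre over $\ell$ is therefore a family $\mathcal E$ of divisors on $\ell$ with $\dim\mathcal E\le2n-3$. The set $\ell\cap Z$ consists of $d$ general points of $\ell$, so the support of a member of $\mathcal E$ contains at most $2n-3$ of them.

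The general line of an arc $\beta$ through $\ell$ is not contained in $X$. Hence the divisors $X\cap\beta(b)$ have a limit in $\mathcal E$, and its support contains every persisting point. So $\ell$ is $(d-2n+3)$-rigid. Since $d/2\le d-2n+3\le\sqrt M$, Theorem \ref{thm} gives the claim. \qed

\subsection{Proof of Corollary \ref{cor}(b)}
Suppose that $s$ points persist along an arc $\beta$. By (F2), applied to the components of $Z_\beta$ which dominate $B$, the general line of the arc is an $s$-secant. This is excluded by hypothesis. Hence every $k$-secant is $(k-s+1)$-rigid, and $k-s+1\ge k/2$. \qed

\subsection{Proof of Corollary \ref{cor}(c)}
This follows from Theorem \ref{thm} and the next lemma, which holds for every $k\ge1$.

\begin{Lemma}[Planes and quadrics]\label{lem:quadric}
Let $Z\subset\PP^3$ be a union of lines, and let $\ell\not\subset Z$ be a line which is not $k$-rigid. Then there is a plane or smooth quadric $Q\supset\ell$ such that all but at most $k$ points of $\ell\cap Z$ are on lines of $Z$ contained in $Q$.
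\end{Lemma}

\begin{proof}
Take an arc $\beta$ along which at most $k-1$ points are lost. Through each persisting point $P_i$ there is a line $\Lambda_i\subset Z$ which meets all $\beta(b)$. We need $Q\supset\ell$ containing all but at most one of the $\Lambda_i$. This is trivial if there are at most two of them.

Suppose that two of them span a plane $Q$. Their common point is not on $\ell$, so all $\beta(b)$ lie in $Q$. If $\Lambda_i\not\subset Q$, then all $\beta(b)$ pass through $P_i$. This can happen for at most one $i$.

Otherwise the $\Lambda_i$ are pairwise skew. Three of them lie on a smooth quadric $Q$, and all $\beta(b)$ belong to the opposite ruling. Each $\Lambda_i$ then meets $Q$ in infinitely many points, so it lies on $Q$.
\end{proof}

\section{Lines meeting many other lines}\label{s:val}

Let $S$ be as in Theorem \ref{thm:val}. By Salmon's bound it contains at most $11d^2$ lines. We need two classical estimates.

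\begin{Lemma}\label{lem:classical}
\begin{enumerate}[(a)]
\item Among any $N$ lines on $S$ there are at most $12dN$ ordered pairs of distinct lines which meet.
\item A line $\Lambda\subset S$ meets at most $4d$ other lines at points lying on three or more lines of $S$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) A line has self-intersection $2-d$. By the Hodge index theorem, the sum of the $N$ lines has self-intersection at most $N^2/d\le11dN$.

(b) The curves residual to $\Lambda$ in the planes through $\Lambda$ define a morphism $\Lambda\to\PP^1$ of degree $d-1$ (cf.~\cite[Sect.~3]{RS}). If $r$ lines of $S$ pass through a point of $\Lambda$, they all lie in the tangent plane, so the ramification index there is at least $r-1$. The Hurwitz formula gives $\sum(r-2)\le2d-4$, where the sum is over the points with $r\ge3$. For these points $r-1\le2(r-2)$.
\end{proof}

Let $\mM$ be a set of $M$ lines in $\PP^3$, with union $Z$. By a \emph{sheet} we mean the set of lines in a plane, or one ruling of a smooth quadric. Its \emph{weight} is the number of its members which belong to $\mM$.

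\begin{Lemma}[Heavy sheets]\label{lem:sheets}
For $k\ge2$, the total weight of the sheets of weight at least $2k$ is $O(M^3/k^4+M)$.
\end{Lemma}

\begin{proof}
Let $1\le j\le\sqrt M$. We first show that there are $O(M^3/j^5)$ sheets of weight at least $j+2$.

For planes, intersect with a general plane and use Theorem \ref{thm} with $n=2$. This gives $O(M^2/j^3)$, which suffices because $j^2\le M$.

For a ruling, let $V$ be the opposite ruling. Its general member meets $j+2$ lines of the sheet at smooth points of $Z$. An arc along which three of these points persist consists of transversals to three skew lines, so it lies in $V$. Thus $V$ is $j$-rigid. Since $\delta(V)=2$, Theorem \ref{thm:fam} with $n=3$ and $a=1$ gives the bound.

In particular there are $O(\sqrt M)$ sheets of weight at least $\lfloor\sqrt M\rfloor+2$. Two sheets share at most two lines, so by inclusion--exclusion their total weight is $O(M)$. Summing over dyadic ranges of $j\ge k$, the other sheets of weight at least $2k$ contribute $O(M^3/k^4)$.
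\end{proof}

\subsection{Proof of Theorem \ref{thm:val}}
Let $\mM$ consist of the $M$ lines on $S$ which meet at least $td$ others, and let $Z$ be their union. By Salmon's bound we may assume that $t$ exceeds a large absolute constant. We may also assume $M\ge400d/t$. Then
\[
k=\Bigl\lfloor\frac{tM}{100d}\Bigr\rfloor\quad\text{satisfies}\quad k\ge4\quad\text{and}\quad k\ge\frac{tM}{200d}.
\]
For a line $\ell\subset S$ outside $\mM$, put $r_\ell=\#(\ell\cap Z)$. There are at least $tdM$ pairs $(\Lambda,\ell)$ of distinct incident lines on $S$ with $\Lambda\in\mM$. Discard those with $\ell\in\mM$, and those whose common point lies on a third line of $S$. Lemma \ref{lem:classical} then gives
\begin{equation}\label{eq:inc}
\sum_\ell r_\ell\ge(t-16)\,dM.
\end{equation}
We bound this sum from above in three parts.

First, the lines with $r_\ell<4k$ contribute at most $44kd^2\le tdM/2$.

Second, consider the lines with $r_\ell\ge4k$ which are $\lfloor r_\ell/2\rfloor$-rigid. By Theorem \ref{thm}, for $j\le\sqrt M$ only $O(M^4/j^6)$ of them have $r_\ell\ge2j$. So those with $r_\ell\ge2\lfloor\sqrt M\rfloor$ are $O(M)$ in number. By Lemma \ref{lem:classical}(a), applied to these lines together with $\mM$, they contribute $O(dM)$. By dyadic summation the others contribute $O(M^4/k^5)$.

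Third, each remaining line $\ell$ lies, by Lemma \ref{lem:quadric}, on the plane or quadric of a sheet of weight at least $r_\ell/2\ge2k$. A plane or quadric contains at most $2d$ lines of $S$. By Lemma \ref{lem:sheets}, these lines contribute $O(dM^3/k^4+dM)$.

Comparing with \eqref{eq:inc}, and using that $t$ is large, we find
\[
tdM=O\Bigl(\frac{M^4}{k^5}+\frac{dM^3}{k^4}\Bigr)=O\Bigl(\frac{d^5}{t^4M}\Bigr).
\]
Hence $M=O(d^2/t^{5/2})$. \qed

\begin{Remark}
The term $d/t$ cannot be omitted. For a general form $g$ of degree $d$, the surface
\[
x_3x_1^{d-1}+x_4x_2^{d-1}+g(x_3,x_4)=0
\]
is smooth. For $d=4$ it belongs to the family $\mathcal Z$ of \cite{RS}. Each of the $d$ planes given by $g=0$ cuts it in $d$ lines, so the line $x_3=x_4=0$ meets $d(d-1)$ others. We do not know whether the exponent $5/2$ in Theorem \ref{thm:val} is optimal.
\end{Remark}

\end{document}
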